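\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\numberwithin{equation}{section}

\title[Continuity of the stress]{Continuity of the stress in two-dimensional perfect plasticity: plates and plane strain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stress is continuous in the interior of the domain for two classical vectorial problems of Hencky perfect plasticity with the von Mises criterion: the bending of a plate, and plane strain. Nothing is assumed about the plastic zone, and hinges and slip lines are allowed. The proof is based on an approximate maximum principle for Hencky's invariants, obtained by a De Giorgi iteration on their level curves.
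\end{abstract}

\maketitle

\noindent{\bf Mathematics Subject Classification:} 74C05, 74K20, 49N60.

\section{Introduction}

In a perfectly plastic body the strain may concentrate on slip lines and hinges, so regularity can be expected only of the stress. The basic result is that the stress belongs to $H^1_{\rm loc}$. For the von Mises criterion this is due to Seregin in the static case (see \cite{FS}) and to Bensoussan and Frehse \cite{BeF} for quasistatic evolutions. Other curved yield surfaces are treated in \cite{BGM}. For plates it was proved in \cite{Se93,Demy,DM} and, in the presence of inertia, by Gidoni, Maggiani and Scala \cite{GMS}, whose paper is our starting point.

In two dimensions $H^1$ functions just fail to be continuous. This gap matters, because the model is formulated through the values of the stress on the support of a singular measure. The flow rule has therefore been interpreted by duality \cite{KT} or through quasi-continuous representatives \cite{FGM,BM}. We close the gap for the static problem.

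\subsubsection*{Formulation of the model}
Let $\Om\subset\R^2$. We treat two problems.
\begin{itemize}
\item[(P)] \emph{Plate in bending.} The unknowns are the deflection $u$ and the bending moment $\sigma$. The strain is $\E u=D^2u$, and the yield function is $\rho(\sigma)=(|\sigma|^2-\frac13(\tr\sigma)^2)^{1/2}$.
\item[(S)] \emph{Plane strain.} The unknowns are the planar displacement $u$ and the Cauchy stress $\sigma$. The strain $\E u$ is the symmetric gradient, and $\rho(\sigma)=|\sigma_D|$ is the norm of the planar deviator.
\end{itemize}
With $\A$ an isotropic compliance tensor, the equations are the following.
\begin{itemize}
\item[(h1)] \emph{Decomposition of the strain:} $\E u=\A\sigma+p$.
\item[(h2)] \emph{Equilibrium:} $\Div\Div\sigma=g\in L^\infty(\Om)$ in case (P), and $\Div\sigma=0$ in case (S).
\item[(h3)] \emph{Stress constraint:} $\rho(\sigma)\le1$.
\item[(h4)] \emph{Normality:} $p$ belongs to the normal cone to $\{\rho\le 1\}$ at $\sigma$.
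\end{itemize}
Under a safe-load condition the stress exists and is unique, while $p$ is only a measure \cite{Te,KT,Deme}. The yield set in (P) is the ellipsoid used in \cite{DM,GMS}. Here it constrains the moment, as in \cite{Deme,Se93,Demy}.

\subsubsection*{Main result}
Theorem \ref{main} states that in both cases $\sigma$ is continuous in $\Om$, and that locally
\[
|\sigma(x)-\sigma(y)|\le C\,\big|\log|x-y|\big|^{-\gamma_1}
\]
for some $\gamma_1>0$. In particular the pressure in (S), which the constraint does not control, is locally bounded. Moreover the set $\{\rho(\sigma)<1\}$ is open and (h4) holds pointwise (Corollary \ref{cor}).

\subsubsection*{Strategy of the proof}
The $H^1$ estimate controls an energy density $W\gtrsim\mu|\nabla\sigma|^2$, where $\mu-1$ is the plastic multiplier. The integral of $W$ over a domain equals a flux through its boundary. If the equations are elliptic along the boundary, this flux is quadratic in $\nabla\sigma$. Ellipticity fails on the whole yield surface in case (S), and on two curves in it in case (P). There the flux is only linear in $\nabla\sigma$, with the unbounded coefficient $\mu$, and hole filling on circles gives no decay.

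We replace circles by level curves of the invariants $R_{1,2}=\pi\pm m_*\theta$. Here $\theta$ is the angle of the principal axes, and $\pi$ is the pressure or a potential of the shear force. On such a curve the leading part of the flux of one directional component of $W$ vanishes, however large $\mu$ is. This component is then small inside the curve, and so is the total flux through a further level curve (Lemma \ref{step}). Iterating, we find that $R_1$ and $R_2$ can exceed their boundary values only by a small amount. A truncation argument (Lemma \ref{trunc}) supplies the initial smallness, and the Courant--Lebesgue lemma supplies circles on which the stress is almost constant.

\subsubsection*{Comparison with earlier results}
The closest work is that of Seregin \cite{Se96}, who gave explicit criteria for the local continuity of the stress in two-dimensional problems; see also the partial regularity theory in \cite{FS}. We claim no novelty for continuity near states where the equations are elliptic. What is new, to our knowledge, is continuity at every point, including the hyperbolic and parabolic plastic states. Bul\'\i\v cek and Frehse \cite{BuF} proved that the stress is in $BMO$. In the scalar anti-plane model \cite{BaF} the stress derives from one potential with a gradient constraint, and comparison arguments such as those of \cite{DS} apply. They are not available in (P) or (S).

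Lemma \ref{energy} is a version of the known $H^1$ estimate. In case (S) the functions $R_i$ are Hencky's invariants, and Lemma \ref{ident} encodes the Hencky and Geiringer relations of slip-line theory \cite{Hill}. The iteration over levels follows De Giorgi.

\medbreak
Section 2 fixes the notation. Section 3 introduces the problem, its approximation and the basic identities. Section 4 contains the estimates on the approximating solutions, and Section 5 the main theorem.

\section{Mathematical preliminaries and notation}

\subsubsection*{Matrices and forms}
We write $J$ for the counterclockwise rotation by a right angle. For a symmetric $2\times2$ matrix $Z$ we set
\[
Z_D=Z-\tfrac12(\tr Z)I,\qquad \B Z=Z-\tfrac13(\tr Z)I,\qquad |Z|_r^2=\B Z:Z,
\]
so that $\frac13|Z|^2\le|Z|_r^2\le|Z|^2$. We use $(\nabla v)_{ij}=\partial_jv_i$, and the divergence of a matrix is taken by rows. Two-forms are identified with functions through $dx_1\wedge dx_2$.

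\subsubsection*{Level curves}
A \emph{loop} is a smooth, positively oriented, simple closed curve $\Gamma$, and $|\Gamma|$ is its length. The letter $D$, with or without indices, denotes the open region enclosed by a loop.

\begin{lemma}\label{levels}
Let $\phi\in C(\overline D)$ be smooth on $\{\phi>t\}$, with $\phi\le t$ on $\partial D$ and $\phi(x_0)>t+\tau$ for some $x_0\in D$, $\tau>0$. Let $f_1,\dots,f_j\ge0$ be Borel functions. Then there is a loop $\Gamma'=\partial D'$, with $x_0\in D'\subset D$, on which $\phi$ equals a regular value in $(t,t+\tau)$, and
\[
\int_{\Gamma'}f_i\le\frac{j+1}\tau\int_{D\cap\{\phi>t\}}f_i|\nabla\phi|,\qquad i=1,\dots,j.
\]
\end{lemma}

\begin{proof}
By Sard's theorem, the coarea formula and Chebyshev's inequality, the estimates hold on the whole level set of some regular value $t'\in(t,t+\tau)$. Take the outer boundary of the component of $\{\phi>t'\}$ that contains $x_0$.
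\end{proof}

We call $\Gamma'$ a \emph{good loop of $\phi$ in $(t,t+\tau)$}.

\section{Mechanical preliminaries and setting of the problem}

\subsubsection*{The stress problem}
Let $\Om$ be a bounded connected Lipschitz open set. The material is homogeneous and isotropic. After rescaling $u$ and $\sigma$, the yield limit is $1$ and
\[
\A Z=Z_D+\tfrac a2(\tr Z)I,\qquad a>0 .
\]
We put $N(Z)=\B Z$ in case (P) and $N(Z)=Z_D$ in case (S), so that $\rho(Z)^2=N(Z):Z$.

Let $X=H^2(\Om)$ in case (P) and $X=H^1(\Om;\R^2)$ in case (S). The boundary conditions are given by $w\in X$ and by a closed subspace $V\subset X$ containing the test functions. This covers clamped, supported, free and mixed boundaries. The loads are represented by a symmetric field $\chi\in L^2$ which satisfies (h2) and the safe-load condition
\[
\rho(\chi)\le1-\gamma_0\quad\text{a.e. in }\Om,\qquad\gamma_0\in(0,1].
\]
The equilibrated stresses form the affine subspace $\mathcal S=\chi+(\E V)^\perp$ of $L^2$.

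\begin{definition}\label{defstress}
The \emph{stress} $\sigma$ is the unique minimizer of
\[
\mathcal I(\tilde\sigma)=\int_\Om\big(\tfrac12\A\tilde\sigma:\tilde\sigma-\tilde\sigma:\E w\big)
\]
among all $\tilde\sigma\in\mathcal S$ with $\rho(\tilde\sigma)\le1$ a.e.
\end{definition}

This is the usual dual formulation of (h1)--(h4), see \cite{Te,FS}.

\subsubsection*{Penalization}
Fix a smooth convex $\Lambda\colon\R\to\R$ with $\Lambda(t)=0$ for $t\le0$ and $\Lambda(t)=t-1$ for $t\ge2$. For $\delta\in(0,1)$ set
\[
\psi(\rho)=\int_0^\rho\Lambda\Big(\frac{r-1}\delta\Big)dr,\qquad \la(\rho)=\frac{\psi'(\rho)}\rho,\qquad\mu=1+\la .
\]
Then $\la=0$ for $\rho\le1$. Since $\Lambda(t)\le t\Lambda'(t)\le t\le1+\Lambda(t)$ for $t\ge0$, the function $\la$ is nondecreasing and
\begin{equation}\label{lam}
\la\le\rho(\rho-1)\la'\le\rho\mu,\qquad \rho-1\le\delta\rho\mu\qquad\text{for }\rho\ge1 .
\end{equation}

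\begin{lemma}\label{approx}
There are $u_\delta,\sigma_\delta$, smooth in $\Om$, which satisfy
\begin{equation}\label{law}
\E u_\delta=\A\sigma_\delta+\la(\rho(\sigma_\delta))N(\sigma_\delta)
\end{equation}
and {\rm(h2)}, in case {\rm(P)} with a smooth load $g_\delta$ such that $\|g_\delta\|_\infty\le\|g\|_\infty$. Moreover $\sigma_\delta\rightharpoonup\sigma$ in $L^2$ as $\delta\to0$, and
\begin{equation}\label{apriori}
\int_\Om\big(|u_\delta|^2+|\sigma_\delta|^2+\mu(1+\rho^2)\big)\le C ,
\end{equation}
where $\rho=\rho(\sigma_\delta)$, $\mu=\mu(\rho)$, and $C$ is independent of $\delta$.
\end{lemma}

\begin{proof}
Let $\sigma_\delta$ minimize $\mathcal I(\tilde\sigma)+\int_\Om\psi(\rho(\tilde\sigma))$ on $\mathcal S$. The space $\E V$ is closed, by the Korn and Poincar\'e inequalities. Hence \eqref{law} holds for some $u_\delta\in w+V$. Test \eqref{law} with $\sigma_\delta-\chi$. Since
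\[
\la N(\sigma_\delta):(\sigma_\delta-\chi)\ge\la\rho(\rho-1+\gamma_0)\ge\gamma_0\la\rho^2,
\]
we obtain a bound on $\int(|\sigma_\delta|^2+\la\rho^2)$, and so on $\|\E u_\delta\|_{L^1}$. Subtracting from $u_\delta$ an element of $\ker\E$, and using the embeddings of $BD$ and $BH$ into $L^2$ \cite{Te}, we get \eqref{apriori}. By \eqref{lam}, $\int((\rho-1)^+)^2\le C\delta$. Thus every weak limit of $\sigma_\delta$ is admissible. It equals $\sigma$, because $\mathcal I(\sigma_\delta)\le\mathcal I(\sigma)$.

For fixed $\delta$, \eqref{law} reads $\sigma_\delta=DF(\E u_\delta)$, where $F$ is smooth and $D^2F$ lies between two positive constants. In dimension two, solutions of such equations with smooth loads are smooth in the interior. Indeed, difference quotients and higher integrability give $\E u_\delta\in C^{0,\alpha}_{\rm loc}$, and then Schauder theory applies (see \cite{Gi}). If $g$ is not smooth, we replace $u_\delta$ by the solution in $u_\delta+H^2_0(\Om)$ with a mollified load $g_\delta$. By strong monotonicity this changes $u_\delta$ arbitrarily little in $H^2$, so the other conclusions persist.
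\end{proof}

\subsubsection*{A common first order system}
Fix a disc $B_0$ of radius $r_0\le1$ whose concentric double is compactly contained in $\Om$. The radius is small in terms of $a$ and $\|g\|_\infty$, as required in Lemma \ref{loop}. From now on $C$ and $c$ are positive constants independent of $\delta$, and we write $u,g$ for $u_\delta,g_\delta$.

In case (P) we put $\iota=1$, $b=0$, $z=0$, $M=\sigma_\delta$, $v=\nabla u$ and $\xi=D^2u$. Integrating $g$ in $x_1$ we find, on the doubled disc, a smooth field $G$ with $\Div G=g$ and $|G|\le 2r_0\|g\|_\infty$. We define $\pi$ by $\Div M-G=-J\nabla\pi$.

In case (S) we put $\iota=0$, $b=a$, $G=0$, $g=0$, $\pi=\frac12\tr\sigma_\delta$, $M=J(\sigma_\delta)_D$ and $v=Ju$. The matrix $M$ is symmetric and trace free. We define $z$ by $\nabla u=\E u-zJ$, and set $\xi=\mu M+zI$.

In both cases $\rho=|M|_r$ and
\begin{equation}\label{sys}
\xi=\A M+\la\B M+zI,\qquad\nabla v=\xi+b\pi J,\qquad\Div M=G-J\nabla\pi .
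\end{equation}
The second equation gives the compatibility conditions
\begin{equation}\label{curl}
\partial_2\xi_{11}=\partial_1\xi_{12}-b\,\partial_1\pi,\qquad\partial_1\xi_{22}=\partial_2\xi_{12}+b\,\partial_2\pi .
\end{equation}
For a unit vector $e$ let
\[
W_e=\partial_e\xi:\partial_eM+2b(\partial_e\pi)^2=(\A+\la\B)\partial_eM:\partial_eM+\rho\la'(\partial_e\rho)^2+2b(\partial_e\pi)^2,
\]
and let $W=W_{e_1}+W_{e_2}$. By \eqref{lam},
\begin{equation}\label{coer}
\mu|\partial_eM|^2+b(\partial_e\pi)^2\le CW_e,\qquad\la'|\nabla\rho|^2\le W,\qquad\la|\nabla\rho|^2\le(\rho-1)^+W .
\end{equation}
We shall use the notation
\[
n=|\nabla M|+\iota,\qquad Y(U)=\int_U(W+\iota\mu),\qquad\ell(\Gamma)=\int_\Gamma n,\qquad L(\Gamma)=\int_\Gamma\mu n .
\]
Note that $|\nabla\pi|\le Cn$, $\ell\le L$ and $\int_U\mu n^2\le CY(U)$.

The loss of ellipticity is measured by
\[
s=\big((\rho^2-1)^2+\iota(\det\B M)^2\big)^{1/2},
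\]
which is a Lipschitz function of $M$ on $\{\rho\le2\}$.

\begin{lemma}\label{ellip}
Where $\rho\le2$ we have
\[
|\nabla\xi|\le C(\mu|\nabla M|+|\nabla\la|),\qquad s|\nabla\la|\le C\mu|\nabla M| .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{sys}; in case (S), $\nabla z$ is recovered from \eqref{curl}. By \eqref{lam}, $|\rho-1||\nabla\la|\le\mu|\nabla M|$. In case (P), \eqref{curl} also gives $|(\B M)J\nabla\la|\le C\mu|\nabla M|$, and hence $|\det\B M||\nabla\la|\le C\mu|\nabla M|$.
\end{proof}

\subsubsection*{The flux}
Let $Q=\Div M$ and
\[
q=Q_1\,dx_2-Q_2\,dx_1=d\pi+JG\cdot dx,\qquad\text{so that}\quad dq=g .
\]
For a field $Z$ of symmetric matrices define the one-form
\[
\Theta[Z]=Z_{11}(q-dM_{12})+Z_{22}(q+dM_{12})+Z_{12}(dM_{11}-dM_{22}).
\]
It equals $(\tr Z)q-Z:(dM\,J)$, so it is unchanged by a rotation of the axes. Clearly $|\Theta[Z]|\le C|Z||\nabla M|$. We set $\Theta=\Theta[\xi]$.

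Where $M_D\ne0$, let $M_1<M_2$ be the eigenvalues of $M$, with local eigenvectors $\alpha=(\cos\theta,\sin\theta)$ and $\beta=J\alpha$. Put $m=M_2-M_1$. The matrix $\xi$ has the same eigenvectors, and its eigenvalues satisfy $\kappa_2-\kappa_1=\mu m$. We define
\[
\omega_1=q+m\,d\theta,\qquad\omega_2=q-m\,d\theta .
\]

\begin{lemma}\label{ident}
We have
\begin{equation}\label{dTheta}
d\Theta=W+g\tr\xi .
\end{equation}
Where $M_D\neq0$ we also have $\Theta=\kappa_1\omega_1+\kappa_2\omega_2$ and
\begin{align}
d\kappa_1\wedge\omega_1&=W_\alpha+(b\,d\pi-\mu m\,d\theta)\wedge dM_2,\label{I1}\\
d\kappa_2\wedge\omega_2&=W_\beta+(b\,d\pi+\mu m\,d\theta)\wedge dM_1,\label{I2}\\
\omega_1(\alpha)&=2m\,\partial_\alpha\theta-\partial_\beta M_2,\qquad\omega_1(\beta)=\partial_\alpha M_1.\label{om1}
\end{align}
\end{lemma}

\begin{proof}
In any positively oriented Cartesian coordinates,
\begin{align*}
q-dM_{12}&=\partial_1M_{11}\,dx_2-(2\partial_1M_{12}+\partial_2M_{22})\,dx_1,\\
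q+dM_{12}&=(\partial_1M_{11}+2\partial_2M_{12})\,dx_2-\partial_2M_{22}\,dx_1 .
\end{align*}
When $b\neq0$ we have $q=d\pi$, and the two expressions in parentheses equal $-2\partial_1\pi-\partial_2M_{22}$ and $2\partial_2\pi-\partial_1M_{11}$. Expanding and using \eqref{curl}, we find
\begin{align*}
d\xi_{11}\wedge(q-dM_{12})-d\xi_{12}\wedge dM_{22}&=W_{e_1}+b\,d\pi\wedge dM_{22},\\
d\xi_{22}\wedge(q+dM_{12})+d\xi_{12}\wedge dM_{11}&=W_{e_2}+b\,d\pi\wedge dM_{11}.
\end{align*}
Adding these gives \eqref{dTheta}, because $b\tr M=0$. For the other formulas, fix a point and take $\alpha,\beta$ at that point as axes. There $dM_{ii}=dM_i$, $d\xi_{ii}=d\kappa_i$, $dM_{12}=-m\,d\theta$ and $d\xi_{12}=-\mu m\,d\theta$.
\end{proof}

\begin{lemma}\label{energy}
There is $Y_0\ge1$, independent of $\delta$, with $Y(B_0)\le Y_0$.
\end{lemma}

\begin{proof}
Let $\varphi=\zeta^4$, where $\zeta$ is a cut-off function supported in the doubled disc and equal to $1$ on $B_0$. By \eqref{dTheta},
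\[
\int\varphi W=-\int d\varphi\wedge\Theta-\int\varphi g\tr\xi .
\]
In case (P) we have $|\xi|\le C\mu|M|$, and we conclude by \eqref{coer}, Young's inequality and \eqref{apriori}.

In case (S) we have $\Theta=\Theta[\mu M]+2z\,d\pi$, and the only new term is a multiple of $\int z\nabla\varphi\cdot J\nabla\pi$. Write $zI=(\nabla v)^T-\mu M+b\pi J$. Since $J\nabla\pi$ is divergence free,
\[
\int(\nabla v)^T\nabla\varphi\cdot J\nabla\pi=-\int v\cdot D^2\varphi\,J\nabla\pi .
\]
Hence $\int\zeta^4W\le C\int\zeta^2(\mu|M|+|\pi|+|u|)|\nabla M|$, and we conclude in the same way.
\end{proof}

\section{The approximating problem: regularity}

All discs and loops in this section lie in $B_0$. We say that $\phi\in C(\overline D)$ is \emph{admissible above $t$} if $\phi\le t$ on $\partial D$, and if on $\{\phi>t\}$ the function $\phi$ is smooth with $|\nabla\phi|\le Cn$. For such a function we always include $\mu n$ among the $f_i$ of Lemma \ref{levels}. Thus a good loop $\Gamma'$ in $(t,t+\tau)$ satisfies
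\begin{equation}\label{good}
\ell(\Gamma')\le L(\Gamma')\le CY(D)/\tau .
\end{equation}

\subsubsection*{Elliptic states}

\begin{lemma}\label{loop}
Let $\Gamma=\partial D$, with $\rho\le2$ on $\Gamma$ and $\ell(\Gamma)\le1$.
\begin{itemize}
\item[(i)] In case {\rm(P)}, $\int_D(\mu+|\xi|)\le C|\Gamma|\int_\Gamma\mu\le C\ell(\Gamma)L(\Gamma)$.
\item[(ii)] If $s\ge\tau$ on $\Gamma$, where $0<\tau\le1$, then $Y(D)\le C\ell(\Gamma)L(\Gamma)/\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Subtract constants from $v$ and $\pi$ so that they vanish at a point of $\Gamma$. Then $|v|\le C\int_\Gamma\mu$ and $|M+\pi J|\le C$ on $\Gamma$. By \eqref{sys},
\[
\int_DM:\xi=\int_\Gamma v\cdot(M+\pi J)\nu-\int_Dv\cdot G ,
\]
where $\nu$ is the outer normal. Integration along horizontal lines gives $\int_D|v|\le2r_0(\int_D|\xi|+\int_\Gamma|v|)$. Therefore
\[
\int_DM:\xi\le C|\Gamma|\int_\Gamma\mu+4r_0^2\|g\|_\infty\int_D|\xi| .
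\]
We have $\mu+|\xi|\le C(1+M:\xi)$, with $C$ depending only on $a$, and $|D|\le|\Gamma|^2$. For small $r_0$ the last term is absorbed, and (i) follows.

(ii) Let $\xi_0$ be the value of $\xi$ at a minimum point of $\mu$ on $\Gamma$. By \eqref{dTheta},
\[
\int_DW=\int_\Gamma\Theta[\xi-\xi_0]-\int_Dg\tr(\xi-\xi_0).
\]
By Lemma \ref{ellip}, $|\xi-\xi_0|\le CL(\Gamma)/\tau$ on $\Gamma$, which bounds the first term. In case (P), the second term and $\int_D\mu$ are bounded by (i) and by $|\xi_0||D|\le C|\Gamma|\int_\Gamma\mu$.
\end{proof}

\begin{lemma}\label{ext}
There is $c_0>0$ with the following property. Let $\phi$ be admissible above $t$ in $D$, and let $0<\tau\le1$. Assume that $\rho\le2$ and $s\ge\tau$ on $\{t<\phi<t+\tau\}$, and that $Y(D)\le c_0\tau^3$. Then $\phi\le t+\tau$ in $D$.
\end{lemma}

\begin{proof}
Suppose that $\phi(x_0)>t+\tau$. Put
\[
y_j=2^{-j}c_0\tau^3,\qquad\tau_j=C_0(y_j/\tau)^{1/2},\qquad t_0=t,\qquad t_{j+1}=t_j+\tau_j,\qquad D_0=D .
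\]
We choose first $C_0$ large, and then $c_0$ so small that $\sum\tau_j<\tau$. Assume that $x_0\in D_j$, that $\phi\le t_j$ on $\partial D_j$, and that $Y(D_j)\le y_j$. Let $\partial D_{j+1}$ be a good loop in $(t_j,t_{j+1})$. By \eqref{good} it has $\ell\le L\le Cy_j/\tau_j\le1$. Lemma \ref{loop} gives
\[
Y(D_{j+1})\le\frac{Cy_j^2}{\tau\tau_j^2}=\frac{Cy_j}{C_0^2}\le y_{j+1}.
\]
The component $U$ of $\{\phi>t+\tau\}$ containing $x_0$ lies in every $D_j$. Hence $Y(U)=0$, so $n=0$ and $\phi$ is constant in $U$. This contradicts $\phi=t+\tau$ on $\partial U$.
\end{proof}

The next lemma will provide the smallness required in Lemma \ref{ext}.

\begin{lemma}\label{trunc}
There is $k\ge3$, depending only on $a$, with the following property. Let $B$ be a disc in which $\rho\le1+h\le2$, where $h>0$. Let $T\ge1$, and let $\Gamma=\partial D\subset B$ be a loop with $\mu\le T$ on $\Gamma$ and $\osc_\Gamma\xi\le T$. Then
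\[
Y(D)\le C\Big(T^k\ell(\partial B)+\iota\int_B\mu+\frac1T+\sqrt h\Big).
\]
\end{lemma}

\begin{proof}
It suffices to find a Lipschitz one-form $\Theta'$ on $\overline B$ such that
\begin{equation}\label{wanted}
\int_\Gamma\Theta'=\int_\Gamma\Theta,\qquad|\Theta'|\le CT^kn,\qquad d\Theta'\ge-C\iota\mu-C\big(T^{-1}+\sqrt h\big)W\quad\text{a.e.}
\end{equation}
Indeed, \eqref{dTheta} gives $Y(D)\le\int_\Gamma\Theta+C\iota\int_B\mu$, while $\int_\Gamma\Theta'=\int_{\partial B}\Theta'-\int_{B\setminus D}d\Theta'$.

\medbreak\noindent\emph{Step 1: case} (P). Let $0<\gamma\le\frac12$ and $k=1+1/\gamma$. Define $H$ by $H(0)=0$ and
\[
H'(\la)=1\ \text{ on }(0,T),\qquad H'(\la)=(T/\la)^\gamma\ \text{ on }(T,T^k),\qquad H'(\la)=0\ \text{ on }(T^k,\infty).
\]
Put $\Theta'=\Theta[\A M+H(\la)\B M]$. The first two properties in \eqref{wanted} are clear. Moreover
\[
d\Theta'=H'\,d\Theta+(1-H')\,d\Theta[\A M]+(H-\la H')\,d\Theta[\B M].
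\]
Here $d\Theta\ge W-C\mu$. Since $dq=g$, we also have
\[
|d\Theta[\A M]|+|d\Theta[\B M]|\le C(|\nabla M|^2+1)\le C'W/\mu+C,
\]
with $C'$ depending only on $a$. The last two terms of $d\Theta'$ vanish where $\la\le T$. Elsewhere the second term is at least $-CW/T-C$.

For $T<\la<T^k$ we have $0\le H-\la H'\le2\gamma\la H'$. If $\gamma$ is small in terms of $a$, the third term is then at least $-H'W-C\mu$, and $H'W$ is compensated by the first term. For $\la\ge T^k$ we have $H\le2T^{k-1}\le2\la/T$, so the third term is at least $-CW/T-C\mu$. This proves \eqref{wanted}.

\medbreak\noindent\emph{Step 2: case} (S). Let $z_0$ be the value of $z$ at a point of $\Gamma$. On $\Gamma$ the eigenvalues of $\xi-z_0I$ lie in $[-3T,3T]$. Choose a smooth $H$ with $H(t)=t$ on this interval, and with
\[
|H|\le CT,\qquad0\le H'\le1,\qquad|H''|\le C/T .
\]
Put $\Theta'=\Theta[H(\xi-z_0I)]$, where $H$ acts on symmetric matrices through their eigenvalues. Then $\Theta'=\Theta-2z_0\,d\pi$ on $\Gamma$, and $|\Theta'|\le CTn$.

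Almost everywhere on $\{M=0\}$ we have $\nabla M=0$, and so $d\Theta'=0$. Elsewhere $\Theta'=H_1\omega_1+H_2\omega_2$, where $H_i=H(\kappa_i-z_0)$. We have $M_2=-M_1=m/2=\rho/\sqrt2$ and $d\omega_1=-d\omega_2=dm\wedge d\theta$. With $H_i'=H'(\kappa_i-z_0)$, formulas \eqref{I1} and \eqref{I2} give
\[
d\Theta'=H_1'W_\alpha+H_2'W_\beta+\frac b2(H_1'-H_2')\,d\pi\wedge dm+\Big(\frac{H_1'+H_2'}2\,\mu m-(H_2-H_1)\Big)dm\wedge d\theta .
\]
The first two terms are nonnegative. The oscillation of $H'$ between $\kappa_1-z_0$ and $\kappa_2-z_0$ is at most $C\min\{1,\mu/T\}$, and $m|\nabla\theta|\le|\nabla M|$. So, by \eqref{coer}, the other two terms are bounded in absolute value by
\[
C\mu\min\{1,\mu/T\}|\nabla M||\nabla\rho|\le C(\mu/T+\la)|\nabla M||\nabla\rho|\le C\big(T^{-1}+\sqrt h\big)W.\qedhere
\]
\end{proof}

\subsubsection*{Degenerate states}
Let $B$ be a disc with $s\le\eta_0$ on $\overline B$, where $\eta_0$ is small. The system is invariant under a change of sign of all the unknowns and of the load. Up to this symmetry,
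\[
(M_1,M_2)=(M_1^*,M_2^*)+O(s),\qquad(M_1^*,M_2^*)=\begin{cases}(1,2)/\sqrt2&\text{in case (P)},\\(-1,1)/\sqrt2&\text{in case (S)}.\end{cases}
\]
Let $m_*=M_2^*-M_1^*$. Since $B$ is simply connected, $\theta$ can be chosen as a smooth real function on $\overline B$, with $|\nabla\theta|\le C|\nabla M|$. We define the invariants
\[
R_1=\pi+m_*\theta,\qquad R_2=\pi-m_*\theta .
\]
They satisfy $|\nabla R_i|\le Cn$ and
\begin{equation}\label{dR}
dR_1=\omega_1+O(s|\nabla M|)-JG\cdot dx .
\end{equation}

We need three consequences of the constitutive law. First, in case (P) the eigenvalues $N_1,N_2$ of $\B M$ satisfy $N_1=O(s)$ and $N_2=1/\sqrt2+O(s)$. By Lemma \ref{ellip} there is then a constant $\kappa_*$ such that
\begin{equation}\label{kP}
|\kappa_1-\kappa_*|\le C\mu s,\qquad|\nabla\kappa_1|\le C\mu|\nabla M|\qquad\text{in case (P)}.
\end{equation}
Second, in both cases
\begin{equation}\label{kS}
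s|\nabla\kappa_1||\nabla M|\le C\sqrt s\,W .
\end{equation}
In case (P) this follows from \eqref{kP}. In case (S) it follows from Lemma \ref{ellip} and \eqref{coer}, since \eqref{lam} gives $s|\nabla\la|\le C\sqrt{s\mu}\,\sqrt{\la'}|\nabla\rho|$.

Third, there is a constant $k_*$ such that
\begin{equation}\label{dM2}
dM_2=k_*\rho\,d\rho+O(s|\nabla M|).
\end{equation}
Indeed, $\rho\,d\rho=N_1dM_1+N_2dM_2$ in case (P), and $M_2=\rho/\sqrt2$ in case (S).

Now set
\[
\Psi=k_*m_*\int_1^\rho\mu(r)r\,dr,\qquad\Xi=\Psi\,d\theta-b(M_2-M_2^*)\,d\pi .
\]
Since $\mu$ is nondecreasing and equals $1$ for $\rho\le1$, we have $|\Xi|\le C\mu sn$. Combining \eqref{I1} with \eqref{dR}--\eqref{dM2}, we obtain the key identity
\begin{equation}\label{key}
d\kappa_1\wedge dR_1=W_\alpha+d\Xi+O\big(\sqrt s\,W+\iota\mu n\big).
\end{equation}

\begin{lemma}\label{step}
Let $\phi\in\{\pm R_1,\pm R_2\}$, let $\tau,\eta\in(0,1]$, and let $0<y\le Y_0$. Let $D\subset B$ satisfy
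\[
Y(D)\le y,\qquad s\le\eta\ \text{ in }D,\qquad\iota\int_D\mu\le\eta y .
\]
Assume that $\phi\le t$ on $\partial D$ and that $\phi(x_0)>t+2\tau$ for some $x_0\in D$. Then there is $D''$, with $x_0\in D''\subset D$ and $\phi\le t+2\tau$ on $\partial D''$, such that
\[
Y(D'')\le C\eta^{1/4}\tau^{-3}y .
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{load}
\iota\int_D\mu n\le C\sqrt\eta\,y .
\end{equation}
By \eqref{dTheta} we have $Y(D'')\le\int_{\partial D''}\Theta+C\eta y$, so it is enough to find a loop with small flux. We first treat $\phi=\pm R_1$.

\medbreak\noindent\emph{Step 1: the energy in the direction $\alpha$.} Let $\Gamma'=\partial D'$ be a good loop in $(t,t+\tau)$. Since $R_1$ is constant on $\Gamma'$,
\[
\int_{D'}d\kappa_1\wedge dR_1=\int_{\Gamma'}\kappa_1\,dR_1=0 .
\]
Moreover $|\int_{\Gamma'}\Xi|\le C\eta L(\Gamma')\le C\eta y/\tau$. Thus \eqref{key} and \eqref{load} give
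\begin{equation}\label{Wa}
\int_{D'}W_\alpha\le C\sqrt\eta\,y/\tau .
\end{equation}

By \eqref{om1}, \eqref{dR} and \eqref{dM2}, we have $|\nabla R_1|\le C(|\partial_\alpha M|+|\nabla\rho|+\eta|\nabla M|+\iota)$. Since $|\rho-1|\le s\le\eta$, \eqref{coer} yields $\la|\nabla R_1|^2\le C(W_\alpha+\eta W+\iota\mu)$. Hence, by \eqref{Wa} and Cauchy--Schwarz,
\begin{equation}\label{lR}
\int_{D'}\la|\nabla\theta||\nabla R_1|\le C\eta^{1/4}y/\tau .
\end{equation}

In case (S) we need one more bound. There \eqref{om1} gives $\partial_\beta M_2=m\,\partial_\alpha\theta-\partial_\alpha\pi$. As $b>0$, it follows that $|\nabla\rho|^2\le CW_\alpha$. Therefore
\[
|d\Xi|\le C(1+\la)|\nabla\rho||\nabla M|\le C\sqrt{W_\alpha W}+C\sqrt\eta\,W,
\]
and \eqref{key} and \eqref{Wa} imply
\begin{equation}\label{kR}
\int_{D'}|d\kappa_1\wedge dR_1|\le C\eta^{1/4}y/\tau\qquad\text{in case (S)}.
\end{equation}

\medbreak\noindent\emph{Step 2: the total flux.} Apply Lemma \ref{levels} in $D'$ on the interval $(t+\tau,t+2\tau)$, with the functions $\mu n$, $\la|\nabla\theta|$, $\iota\mu$ and, in case (S), $|d\kappa_1\wedge dR_1|/|\nabla R_1|$. On a level curve of $R_1$, the last function is the modulus of the tangential derivative of $\kappa_1$. By \eqref{load}, \eqref{lR} and \eqref{kR}, we obtain a loop $\Gamma=\partial D''$ with
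\[
L(\Gamma)\le Cy/\tau,\qquad\int_\Gamma(\la|\nabla\theta|+\iota\mu)+(1-\iota)\osc_\Gamma\kappa_1\le C\eta^{1/4}y/\tau^2 .
\]
Along $\Gamma$ we have $q=-m_*d\theta+JG\cdot dx$. Hence
\[
\Theta=(\kappa_1+\kappa_2)q-\mu m^2d\theta=-\big(2m_*\kappa_1+\mu m(m+m_*)\big)d\theta+O(\iota\mu).
\]
Now $\mu m(m+m_*)=2m_*^2+O(\la+\eta)$ and $\int_\Gamma d\theta=0$. So for every constant $\bar\kappa$,
\[
\Big|\int_\Gamma\Theta\Big|\le C\int_\Gamma\big(|\kappa_1-\bar\kappa|+\la+\eta\big)|\nabla\theta|+C\iota\int_\Gamma\mu .
\]
In case (P) we take $\bar\kappa=\kappa_*$ and use \eqref{kP}. In case (S) we take a value of $\kappa_1$ on $\Gamma$ and use $y\le Y_0$. In both cases the right-hand side is at most $C\eta^{1/4}\tau^{-3}y$.

\medbreak\noindent\emph{Step 3: the second invariant.} In case (S), changing the sign of the solution exchanges the two principal directions and turns $R_1$ into $-R_2$ plus a constant. So the claim for $\pm R_2$ follows from Steps 1 and 2.

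In case (P), take a good loop $\Gamma$ of $\phi=\pm R_2$ in $(t,t+\tau)$ which also satisfies $\int_\Gamma\mu\le C\sqrt\eta\,y/\tau$. This is possible by \eqref{load}. Along $\Gamma$ we have $q=m_*d\theta+JG\cdot dx$, and so
\[
\Theta=\big(2m_*\kappa_1+\mu m(m_*-m)\big)d\theta+O(\mu).
\]
By \eqref{kP} the coefficient of $d\theta$ is $2m_*\kappa_*+O(\mu\eta)$. Hence $|\int_\Gamma\Theta|\le C\sqrt\eta\,y/\tau$.
\end{proof}

\begin{proposition}[Maximum principle]\label{maxp}
Let $\eta_0$ be sufficiently small, independently of $\delta$. If $s\le\eta_0$ on $\overline B$ and $\iota\int_B\mu\le\eta_0$, then
\[
\max_{\overline B}\phi\le\max_{\partial B}\phi+C\eta_0^{1/288}\qquad\text{for }\phi\in\{\pm R_1,\pm R_2\}.
\]
\end{proposition}

\begin{proof}
Let $x_0$ be a maximum point, and suppose that the inequality fails for a large constant $C$. All the levels below are then smaller than $\phi(x_0)$.

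Apply Lemma \ref{step} in $B$ with $y=Y_0$, $\eta=\eta_0$ and $\tau=\eta_0^{1/24}$. We obtain $D_0\ni x_0$ with
\[
Y(D_0)\le y_0:=C\eta_0^{1/8},\qquad\phi\le\max_{\partial B}\phi+2\eta_0^{1/24}\quad\text{on }\partial D_0 .
\]

Assume now that $x_0\in D$, that $\phi\le t$ on $\partial D$, and that $Y(D)\le y$ with $0<y\le y_0$. Set
\[
\eta=2(y/c_0)^{1/3},\qquad\tau=C_0y^{1/36},
\]
where $c_0$ is the constant of Lemma \ref{ext} for the function $s$, and $C_0$ is large. We claim that there is a subregion containing $x_0$, with $\phi\le t+3\tau$ on its boundary, on which $Y\le y/2$.

Let $\Gamma'=\partial D'$ be a good loop in $(t,t+\tau)$. If $y_0$ is small, \eqref{good} gives $\ell(\Gamma')\le1$ and $\osc_{\Gamma'}s\le Cy/\tau\le\eta/4$. If $s\ge\eta/4$ on $\Gamma'$, Lemma \ref{loop}(ii) gives
\[
Y(D')\le Cy^2/(\eta\tau^2)\le y/2 .
\]
Otherwise $s\le\eta/2$ on $\Gamma'$. Since $y=c_0(\eta/2)^3$, Lemma \ref{ext} applied to the function $s$ shows that $s\le\eta$ in $D'$. By Lemma \ref{loop}(i), $\iota\int_{D'}\mu\le Cy^2/\tau^2\le\eta y$. Lemma \ref{step} therefore applies in $D'$. It gives $D''$ with $\phi\le t+3\tau$ on $\partial D''$ and
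\[
Y(D'')\le C\eta^{1/4}\tau^{-3}y\le CC_0^{-3}y\le y/2 .
\]
This proves the claim.

We apply the claim successively with $y=2^{-j}y_0$. The total increase of the level is at most $Cy_0^{1/36}\le C\eta_0^{1/288}$. As at the end of the proof of Lemma \ref{ext}, $\phi(x_0)$ cannot exceed the limit level. This is a contradiction.
\end{proof}

\section{Continuity of the stress}

\begin{theorem}\label{main}
In both cases {\rm(P)} and {\rm(S)}, the stress $\sigma$ of Definition \ref{defstress} has a continuous representative in $\Om$. There is $\gamma_1>0$, depending only on $a$, such that for every compact set $\Om'\subset\Om$ and some constant $C=C(\Om')$, which also depends on the data,
\begin{equation}\label{modulus}
|\sigma(x)-\sigma(y)|\le C\,\big|\log|x-y|\big|^{-\gamma_1}\qquad\text{for }x,y\in\Om',\ 0<|x-y|\le\tfrac12 .
\end{equation}
Moreover $\sigma_\delta\to\sigma$ locally uniformly in $\Om$.
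\end{theorem}

\begin{proof}
Let $x$ belong to the disc concentric with $B_0$ of half the radius. Let $r$ be small, independently of $\delta$. We shall prove that
\begin{equation}\label{goal}
\osc_{B_r(x)}\sigma_\delta\le C|\log r|^{-\gamma_1}\qquad\text{for }\delta\le\delta(r).
\end{equation}

\medbreak\noindent\emph{Step 1: choice of a circle.} By Lemma \ref{energy} and \eqref{apriori}, there is a disc $B$ with centre $x$ and radius $r'\in(r,\sqrt r)$ such that
\[
r'\int_{\partial B}(n^2+\mu)\le C/|\log r| .
\]
For $h=C|\log r|^{-1/2}$ with a suitable $C$, it follows that
\[
\ell(\partial B)\le h,\qquad\osc_{\partial B}(M,\pi)\le h .
\]
Also $\min_{\partial B}\mu\le C/r^2$. By \eqref{lam} we therefore have $\rho\le1+2h$ on $\partial B$ when $\delta$ is small in terms of $r$. Lemma \ref{loop}(i) then gives $\iota\int_B\mu\le C/|\log r|\le h$.

\medbreak\noindent\emph{Step 2: $\rho\le1+4h$ in $B$.} Suppose that $\rho(x_0)>1+4h$, and take a good loop $\Gamma=\partial D$ of $\rho$ in $(1+2h,1+3h)$. On it $s\ge h$, and $\mu\ge h/\delta$ by \eqref{lam}. Thus $L(\Gamma)\le C/h$ and $\ell(\Gamma)\le C\delta/h^2$. For small $\delta$, Lemma \ref{loop}(ii) gives $Y(D)\le C\delta/h^4\le c_0h^3$. Lemma \ref{ext} yields $\rho\le1+4h$ in $D$, a contradiction.

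\medbreak\noindent\emph{Step 3: elliptic levels.} Let $\eps=h^{1/(8k+5)}$, with $k$ as in Lemma \ref{trunc}. We claim the following: if $\phi$ is admissible above $t$ in $B$, and $s\ge\eps$ on $\{t<\phi<t+2\eps\}$, then $\phi\le t+2\eps$ in $B$.

Suppose that $\phi(x_0)>t+2\eps$, and let $\Gamma=\partial D$ be a good loop in $(t,t+\eps)$. Then $L(\Gamma)\le C/\eps$. With $T=\eps^{-8}$, Lemma \ref{ellip} gives
\[
\osc_\Gamma\xi+\osc_\Gamma\mu\le C/\eps^2\le T/2 .
\]
If $\mu\le T$ on $\Gamma$, Lemma \ref{trunc} gives
\[
Y(D)\le C(T^kh+h+T^{-1}+\sqrt h)\le C\eps^5 .
\]
Otherwise $\mu\ge T/2$ on $\Gamma$. Then $\ell(\Gamma)\le C\eps^7$, and Lemma \ref{loop}(ii) again gives $Y(D)\le C\eps^5$. In both cases $Y(D)\le c_0\eps^3$, and Lemma \ref{ext} yields $\phi\le t+2\eps$ in $D$. This contradiction proves the claim.

\medbreak\noindent\emph{Step 4: proof of \eqref{goal}.} Let $C_*\ge1$ be a Lipschitz constant of $s$, as a function of $M$, on $\{\rho\le2\}$. Fix $\bar x\in\partial B$.

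If $s(\bar x)\ge4C_*\eps$, apply Step 3 to $\phi=|(M,\pi)-(M,\pi)(\bar x)|$ with $t=\eps$. We get $\osc_B(M,\pi)\le6\eps$.

If $s(\bar x)<4C_*\eps$, apply Step 3 to $\phi=s$ with $t=5C_*\eps$. We get $s\le\eta_0:=7C_*\eps$ in $B$. The oscillations of $R_1$ and $R_2$ on $\partial B$ are at most $Ch$. By Proposition \ref{maxp} their oscillations in $B$ are at most $C\eps^{1/288}$, and so the same holds for $\pi$ and $\theta$. The eigenvalues of $M$ are within $C\eps$ of constants. Hence $\osc_B(M,\pi)\le C\eps^{1/288}$.

Since $\sigma_\delta$ is a linear function of $(M,\pi)$, we have proved \eqref{goal} with $\gamma_1=1/(576(8k+5))$.

\medbreak\noindent\emph{Step 5: passage to the limit.} A bound on the essential oscillation is preserved by weak convergence in $L^2$. So $\sigma$ satisfies the bound in \eqref{goal} for every small $r$. By a covering argument, $\sigma$ has a continuous representative which satisfies \eqref{modulus}. Finally, on $B_r(x)$ the function $\sigma_\delta-\sigma$ differs from its mean by at most $C|\log r|^{-\gamma_1}$ when $\delta\le\delta(r)$, and the mean tends to zero. This gives local uniform convergence.
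\end{proof}

\begin{corollary}\label{cor}
Along a subsequence, $u_\delta$ converges in $L^1(\Om)$ to a function $u$, which belongs to $BH(\Om)$ in case {\rm(P)} and to $BD(\Om)$ in case {\rm(S)}. There is a finite measure $\la_0\ge0$, vanishing on the open set $\{\rho(\sigma)<1\}$, such that
\[
\E u=\A\sigma+N(\sigma)\la_0\qquad\text{as measures in }\Om .
\]
In case {\rm(P)}, let $\Sigma$ be the relatively closed set where the principal moments are $(1,2)/\sqrt2$ or $(-2,-1)/\sqrt2$. In $\Om\setminus\Sigma$ the measure $\la_0$ is a function, and $\sqrt{1+\la_0}\in H^1_{\rm loc}(\Om\setminus\Sigma)$. In particular, the singular part of $D^2u$ is concentrated on $\Sigma$.
\end{corollary}

\begin{proof}
By \eqref{apriori} we may assume that $u_\delta\to u$ and that $\la(\rho(\sigma_\delta))\rightharpoonup\la_0$ weakly$^*$ as measures. Local uniform convergence of $\sigma_\delta$ allows us to pass to the limit in \eqref{law}. It also shows that $\la(\rho(\sigma_\delta))=0$, for small $\delta$, on each compact subset of $\{\rho(\sigma)<1\}$.

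In case (P), on a compact subset of $\Om\setminus\Sigma$ we have $s\ge c$ for small $\delta$. There Lemma \ref{ellip} gives $|\nabla\sqrt\mu|^2\le C\mu|\nabla M|^2\le CW$. By Lemma \ref{energy}, $\sqrt\mu$ is bounded in $H^1_{\rm loc}(\Om\setminus\Sigma)$, and the claim follows from Rellich's theorem.
\end{proof}

\begin{remark}
Theorem \ref{main} concerns the static problem and the interior of the domain. We have not proved continuity for evolutions, nor for the model of \cite{DM,GMS}, in which the constraint is imposed on each layer of the plate. Plane stress, and body forces in case (S), are not covered either. We do not know whether the logarithmic modulus can be replaced by a H\"older modulus.
\end{remark}

\end{document}
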